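# Stability conditions, Fourier–Mukai transforms and Bogomolov–Gieseker inequalities on abelian varieties of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every complex abelian variety we construct stability conditions with central charge $-\int e^{-B-i\omega}\mathrm{ch}$ for all complexified ample classes, and we show that derived equivalences permute them. We determine a connected component of the polarized stability manifold. We show that the standard hearts are iterated tilts of the category of coherent sheaves, and we prove sharp Bogomolov–Gieseker inequalities for all Chern characters.

## 1. Introduction

Let $X$ be a complex abelian variety of dimension $g$. Let $T(X)$ be the set of classes $\Omega=B+i\omega\in \mathrm{NS}(X)_{\mathbb C}$ with $\omega$ ample, and put $Z_\Omega=-\int_Xe^{-\Omega}\mathrm{ch}$.

Piyaratne [P1, Conjectures 2.3 and 4.2] conjectured that $Z_\Omega$ is the charge of a stability condition whose heart is an iterated tilt of $\mathrm{Coh}(X)$, and that Fourier–Mukai transforms identify certain of these hearts. His main theorem is the case $g=3$, together with the strong inequality of Bayer–Macrì–Toda [BMT].

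### Previous results

* For $g=3$, see Maciocia–Piyaratne [MP], Bayer–Macrì–Stellari [BMS] and [P2]. A component of the polarized stability manifold is determined in [BMS]. Fu–Li–Zhao [FLZ] determine the whole manifold in Picard rank one.
* On powers of an elliptic curve, Liu [Liu] realized $Z_\Omega$ for product polarizations. Uniqueness on such products is proved in [LMPSZ].
* Li [L2] constructed stability conditions on all smooth projective varieties. By [LLL+] and Cheng [C], they have the full support property. On an abelian variety the construction requires large volume, and the charge is twisted by the Todd class of a projective embedding.
* Cheng–Feyzbakhsh [CF] showed that on threefolds Li's hearts are double tilts. Exact large-volume charges on threefolds with trivial canonical bundle are obtained in [O]. Inequalities for $\mathrm{ch}_3$ on more general varieties are studied in [CF, O, LLPZ].

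### Results

Write $\mathrm{Stab}(X)$ for the space of stability conditions with the support property on the full numerical Grothendieck group.

**Theorem A.** *There is a continuous family $\sigma_\Omega=(Z_\Omega,\mathcal P_\Omega)\in\mathrm{Stab}(X)$, $\Omega\in T(X)$, in which skyscraper sheaves are stable of phase $1$.*

Let $\theta:T(X)\to\mathbb R$ be the continuous branch of $\frac1\pi\arg\int\Omega^g$ with $\theta(zH)=\frac g\pi\arg z$ for $H$ ample and $0<\arg z<\pi$.

**Theorem B.** *Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence between abelian varieties, and let $\Omega\in T(X)$. There are $\Omega'\in T(Y)$ and $\vartheta\in\mathbb R$ such that*
$$\Phi^H(e^\Omega)\in\mathbb C^*e^{\Omega'},\qquad \Phi(\mathcal P_\Omega(\phi))=\mathcal P_{\Omega'}(\phi-\vartheta)\quad\text{for all }\phi .$$
*If the kernel is a vector bundle whose restriction to $X\times\{y\}$ has $c_1/\mathrm{rk}=D_X$, then $\vartheta=\theta(\Omega+D_X)$.*

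Now fix $B,H\in\mathrm{NS}(X)_{\mathbb Q}$ with $H$ ample. Pair objects with polynomials of degree at most $g$ by
$$\langle E,x^j\rangle=\frac{j!}{g!}\,H^{g-j}\mathrm{ch}^B_j(E).$$
Thus $Z_{B+zH}=\langle\,\cdot\,,-(x-z)^g\rangle$. Let $\Lambda$ be the lattice of vectors $(\langle E,x^j\rangle)_{j}$. Let $\mathcal U$ be the set of complex polynomials of degree $g$ with all roots in the upper half-plane $\mathbb H$.

**Theorem C.** *For each $f\in\mathcal U$ with leading coefficient in $\mathbb R_{>0}e^{i\pi\psi}$, there is $\sigma_{f,\psi}\in \mathrm{Stab}(X)$ with charge $\langle\,\cdot\,,f\rangle$ and skyscraper sheaves of phase $\psi$. These include the $\sigma_{B+zH}$. They form a connected component of $\mathrm{Stab}_\Lambda(X)$, homeomorphic to the contractible space $\mathbb C\times\mathrm{Sym}^g\mathbb H$.*

For abelian varieties, this gives the family indexed by interlacing polynomials that is proposed in [L1, Conjecture 1.1].

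Let $C_k=\{t\in\mathbb R^k:t_1<\dots<t_k\}$ and $p_t=\prod(x-t_j)$. For $t\in C_{k-1}$ and $s\in C_k$, write $t\prec s$ if $s_1<t_1<s_2<\dots<t_{k-1}<s_k$. Very weak stability conditions are as in [P1, Definition 2.1].

**Theorem D.** *There are hearts $\mathcal A_t$ of bounded t-structures on $D^b(X)$, for $t\in C_k$ and $0\le k\le g$, with the following properties.*

1. *$\mathcal A_\emptyset=\mathrm{Coh}(X)$.*
2. *If $t\prec s$, then $(\langle\,\cdot\,,-p_s+ip_t\rangle,\mathcal A_t)$ is a very weak stability condition, and its tilt $\mathcal P((\frac12,\frac32])$ is $\mathcal A_s$.*
3. *The heart of $\sigma_{f,1}$ is $\mathcal A_t$, where $t\in C_{g-1}$ consists of the roots of $\operatorname{Im}f$.*
4. *If $t\in C_k$, $k<g$, and $E[1]\in\mathcal A_t$ satisfies $\langle E,p_t\rangle=0$, then*
$$\langle E,x\,p_t\rangle\le0,\qquad \langle E,p_t/(x-t_j)\rangle\ge0\quad(1\le j\le k).$$

Part 4 applies to the semistable objects of slope zero in part 2, and bounds their $\mathrm{ch}_{k+1}$. When some $t_j$ is rational, a shifted semihomogeneous bundle attains the bound. For $k=1$ it is Bogomolov's inequality. For $p_t=x^2-\alpha^2$ it is the strong inequality
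$$H^{g-3}\mathrm{ch}_3^B\le\tfrac{\alpha^2}{6}H^{g-1}\mathrm{ch}_1^B .$$

**Corollary E.** *In every dimension, the heart of $\sigma_{B+zH}$ is obtained from $\mathrm{Coh}(X)$ by $g-1$ tilts at very weak stability conditions, and these hearts satisfy the equivalences of [P1, Conjecture 4.2]. The particular intermediate charges proposed in [P1, Conjecture 2.3] produce these hearts for $g\le7$. For $g\ge24$ that conjecture is false as stated.*

To my knowledge, these results are new for general abelian varieties of dimension $g\ge4$, apart from possible overlap of the $\mathrm{ch}_3$ inequality with the works above. I do not prove that $\mathrm{Stab}_\Lambda(X)$ is connected.

## 2. Tools

We write $\phi^\pm_\sigma(E)$ for the extreme Harder–Narasimhan (HN) phases and $\mathsf m_\sigma(E)$ for the mass. Mass is subadditive in triangles [I]. If the phases of $E$ lie in an interval of length $\frac12$, then $\mathsf m(E)\le2|Z(E)|$. Put
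$$d(\sigma,\tau)=\sup_{E\neq0}|\phi^\pm_\sigma(E)-\phi^\pm_\tau(E)|,\qquad \delta(\sigma,L)=d(\sigma,\sigma\otimes L).$$
All functors are derived. We use the following known results.

**(T1) Deformation** [Br1, Lemma 6.4, Theorem 7.1; Br2]. Stability conditions with equal charges and $d<1$ coincide. Let $\sigma=(Z,\mathcal P)$ have the support property, and let $\varepsilon\le\frac1{10}$. If $|W-Z|<\sin(\pi\varepsilon)|Z|$ on semistable objects, then $W$ is the charge of a deformation $\tau$ of $\sigma$ with $d(\sigma,\tau)\le\varepsilon$. Stability of an object is an open condition.

**(T2) Induction** [Po, Corollary 2.2.2]. Let $h$ be a finite morphism of smooth projective varieties, and let $\sigma$ be a stability condition on the target. Suppose $h_*\mathcal O\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$. Then $Z\circ h_*$ and the categories $\{E:h_*E\in\mathcal P(\phi)\}$ form a stability condition $h^\sharp\sigma$.

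**(T3) Abelian varieties.** Translations and $\mathrm{Pic}^0(X)$ fix every $\sigma\in\mathrm{Stab}(X)$ [Po, Theorem 3.5.1]. Skyscraper sheaves are stable of one phase, and simple semihomogeneous bundles are stable [FLZ, Theorem 1.1, Corollary 2.16]. For an isogeny $h$, the map $h^\sharp$ is a bijection preserving $d$, and both $h_*$ and $h^*$ preserve $\phi^\pm$ [BMS, §6; L2, §§3, 5].

**(T4) A starting point.** Let $L$ be very ample on $X$. There is $\sigma\in\mathrm{Stab}(X)$ with points of phase $1$, with $\delta(\sigma,L)<1$, and with charge $-\int\gamma\,\mathrm{ch}$ for some $\gamma\in1+L\,\mathbb C[L]$.

Indeed, take Li's stability condition [L2] for $X\subset\mathbb P^n$ at volume $a\gg0$. Here $\gamma=e^{-iaL}\mathrm{td}(N_{X/\mathbb P^n})^{-1}$, which is a polynomial in $L$ because $T_X$ is trivial. One has $\delta\le n/(\pi a)$ by [CF, Theorem 2.4 and the proof of Theorem 1.1]. Full support is [C, Corollary B], which uses [LLL+, Theorem 1.3].

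The next lemma is a variant of an estimate in [CF, §2].

**Lemma 2.1.** *Let $Z_t$, $t\in[0,1]$, be a smooth path of charges starting at the charge of $\sigma_0$. Suppose that along every partial lift $\sigma_t$ one has $\operatorname{Re}(\dot Z_t/Z_t)\ge-K$ on stable objects. Then the whole path lifts, and $\mathsf m_{t'}\ge e^{-K(t'-t)}\mathsf m_t$ for $t'\ge t$.*

*If moreover $|\dot Z_t/Z_t|\le K$ on stable objects, then $\mathsf m_{t'}\le e^{K|t-t'|}\mathsf m_t$ and $d(\sigma_t,\sigma_{t'})\le K|t-t'|/\pi$.*

*Proof.* Let $A_j$ be the stable factors of $E$ at $t_0$. They stay stable near $t_0$, so
$$\mathsf m_t(E)\le\sum|Z_t(A_j)|,\qquad\min\phi_t(A_j)\le\phi^-_t(E),\qquad\phi_t^+(E)\le\max\phi_t(A_j),$$
with equality at $t_0$. This bounds the one-sided Dini derivatives of these continuous functions, and gives the estimates wherever the lift exists. The lower bound on mass makes the support constant uniform. By (T1), the lift therefore extends by steps of a fixed size. ∎

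The *$\tau$-truncations* of $E$, for $\tau=(W,\mathcal Q)$, are the objects $A,A'$ in the triangles $A\to E\to A'$ with $A\in\mathcal Q(>\phi)$ and $A'\in\mathcal Q(\le\phi)$, for $\phi\in\mathbb R$. The next lemma is the argument of [Br1, Lemma 6.4], applied to a single object.

**Lemma 2.2.** *Let $\sigma=(Z,\mathcal P)$. Suppose every nonzero $\tau$-truncation $F$ of $E$ satisfies $Z(F)=W(F)$ and $|\phi^\pm_\sigma(F)-\phi^\pm_\tau(F)|\le1$. Then $\phi_\tau^+(E)\le\phi^+_\sigma(E)$ and $\phi^-_\tau(E)\ge\phi^-_\sigma(E)$.*

*Proof.* Truncate at $\phi=\phi_\sigma^+(E)$. Then $A\in\mathcal Q((\phi,\phi+1])$ and $A\in\mathcal P(>\phi-1)$. Both $A'[-1]$ and $E$ lie in $\mathcal P(\le\phi)$, hence so does $A$. If $A\ne0$, then $Z(A)=W(A)$ lies in two disjoint half-open half-planes, which is impossible. The other inequality is dual. ∎

## 3. Tame stability conditions

**Lemma 3.1.** *Let $\sigma\in\mathrm{Stab}(X)$ and let $q:X\to A$ be a homomorphism of abelian varieties. Let $K$ be a sheaf on $A$ with $H^j(K\otimes\alpha)=0$ for all $j>0$ and $\alpha\in\mathrm{Pic}^0(A)$. Then $q^*K\otimes\mathcal P(\ge\phi)\subset\mathcal P(\ge\phi)$.*

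*Proof.* Take $E\in\mathcal P(\ge\phi)$ and $F\in\mathcal P(<\phi)$, and put $N=q_*(E^\vee\otimes F)$. By (T3), $H^j(N\otimes\alpha)=0$ for all $j\le0$ and all $\alpha$. So the Mukai transform $\widehat N$ lies in $D^{\ge1}$, while $\widehat K$ is a sheaf. Hence $\mathrm{Hom}(q^*K\otimes E,F)=\mathrm{Hom}(\widehat K,\widehat N)=0$. ∎

Taking $q=\mathrm{id}$ and using adjunction, we obtain what [L1, L2] call the Bayer property:
$$\phi^\pm(E\otimes L)\ge\phi^\pm(E)\qquad\text{for all ample }L.\tag{1}$$

Put $\sigma^{(m)}=[m]^\sharp\sigma$. Call $\sigma$ **tame** if $\delta(\sigma^{(m)},L)<1$ for some $m\ge1$ and some ample $L$. Tameness is preserved by twists, by the $\mathbb C$-action, by $h^\sharp$ for isogenies $h$, and by the inverse of $[m]^\sharp$.

**Lemma 3.2.** *Let $\sigma$ be tame.*

1. *For every line bundle $M$, $\delta(\sigma^{(m)},M)\to0$ as $m\to\infty$.*
2. *For every stable $E$ and every ample real class $\eta$, $\operatorname{Im}\big(Z(\eta\cdot\mathrm{ch}E)/Z(E)\big)\ge0$.*

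*The tame locus is open and closed in $\mathrm{Stab}(X)$.*

*Proof.* Let $\delta_0=\delta(\sigma^{(m_0)},L)<1$. For $m\gg0$, the bundles $L^{m^2}\otimes M^{\pm m_0^2}$ are ample. So (1) gives
$$\delta(\sigma^{(m)},M)=\delta(\sigma^{(mm_0)},M^{m_0^2})\le\delta(\sigma^{(mm_0)},L^{m^2})=\delta_0 .$$
Let $\sigma_m\to\sigma$ be the small deformations with charges $Z(e^{-M/m^2}\,\cdot\,)$. Then $\sigma_m^{(m)}$ and $\sigma^{(m)}\otimes M$ have equal charges, and their distance is less than $1$ for $m\gg0$. They therefore coincide, which proves part 1.

If $M$ is ample, this equality and (1) give $\phi_{\sigma_m}(E)\le\phi_\sigma(E)$. Expanding in $m^{-2}$ gives part 2 for $\eta=M$, and the general case follows by linearity.

Finally, $\sigma\mapsto\delta(\sigma^{(m)},L)$ is $2$-Lipschitz for $d$, for every $m$. So tameness is open by definition and closed by part 1. ∎

**Proposition 3.3.** *Tame stability conditions $\sigma,\tau$ with the same charge and the same phase of points are equal.*

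*Proof.* After applying $[m]^\sharp$, we may assume that $\delta(\sigma,L)<1$ and $\delta(\tau,L)<1$ for a very ample $L$. For a subspace $W\subset H^0(L)$, let $\mathcal C_W$ be the class of objects $E$ such that $s:E\otimes L^{-1}\to E$ is zero for all $s\in W$.

This class is closed under $\sigma$-truncations and $\tau$-truncations. Indeed, let $A\to E\to A'$ be a truncation at $\phi$. The map $s:A\otimes L^{-1}\to A$ factors through $A'[-1]$. It vanishes because $A\otimes L^{-1}$ has phases $>\phi-1$. The argument for $A'$ is dual.

We show that $\phi^\pm_\sigma=\phi_\tau^\pm$ on $\mathcal C_W$, by induction on $\operatorname{codim}W$. The case $W=0$ is the proposition. If $\operatorname{codim}W\le1$, the objects of $\mathcal C_W$ are supported on at most one point. Their filtration by cohomology sheaves is then the HN filtration for both $\sigma$ and $\tau$.

Otherwise choose a two-dimensional $W'\subset H^0(L)$ with $W'\cap W=0$. For $0\ne E\in\mathcal C_W$ and $0\ne s\in W'$, put $E_s=E\otimes\mathcal O_{\{s=0\}}$, which lies in $\mathcal C_{W+\mathbb Cs}$. For both stability conditions we claim
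$$\phi^+(E)\le\sup_s\phi^+(E_s)\le\phi^+(E)+1 .\tag{2}$$
The second inequality follows from (1). Suppose the first fails, and let $A$ be the top HN factor of $E$. Then
$$s:\mathrm{Hom}(A,E\otimes L^{-1})\to\mathrm{Hom}(A,E)\ne0$$
is bijective for every $0\neq s\in W'$. This is impossible, since its determinant has a zero on $\mathbb P(W')$.

By induction, the middle term of (2) is the same for $\sigma$ and $\tau$. Hence $|\phi^+_\sigma-\phi^+_\tau|\le1$ on $\mathcal C_W$. If $A'$ is the last $\sigma$-HN factor of $E$, then
$$\phi_\tau^-(E)\le\phi^+_\tau(A')\le\phi^-_\sigma(E)+1.$$
By symmetry, $|\phi^-_\sigma-\phi^-_\tau|\le1$ on $\mathcal C_W$ as well. Lemma 2.2, applied in both directions, completes the induction. ∎

## 4. Proof of Theorem A

Let $\sigma_\Omega$ denote the unique tame stability condition with charge $Z_\Omega$ and points of phase $1$, if it exists. By uniqueness,
$$\sigma_\Omega\otimes M=\sigma_{\Omega+M},\qquad h^\sharp\sigma_\Omega=\sigma_{h^*\Omega}\quad(h\text{ an isogeny}).\tag{3}$$

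Let $\sigma=(Z,\mathcal P)$ be tame and let $\eta$ be an ample real class. By Lemma 3.2, the path $Z(e^{-it\eta}\,\cdot\,)$ satisfies Lemma 2.1 with $K=0$. It ends at a tame stability condition $\sigma[\eta]$, and masses do not decrease along it. Uniqueness gives $\sigma[\eta][\eta']=\sigma[\eta+\eta']$. So every $\sigma[\omega]$-semistable $E$ satisfies
$$|Z(e^{-i\eta}\mathrm{ch}E)|\le\mathsf m_{\sigma[\eta]}(E)\le|Z(e^{-i\omega}\mathrm{ch}E)|\qquad\text{if }\eta\text{ and }\omega-\eta\text{ are ample.}\tag{4}$$

Take $\sigma$ from (T4), and let $E$ be $\sigma[aL]$-semistable. The polynomial $P(u)=Z(e^{-iuL}\mathrm{ch}E)$ has degree at most $g$, and $|P|\le|P(a)|$ on $[0,a]$. Markov's inequality gives $|P^{(j)}(a)|\le Ca^{-j}|P(a)|$.

Since $\gamma^{-1}\in1+L\mathbb C[L]$, the difference $Z_{iaL}(E)-P(a)$ is a fixed linear combination of the $P^{(j)}(a)$ with $j\ge1$. It is therefore $O(1/a)|P(a)|$, uniformly in $E$. By (T1), $\sigma_{iaL}$ exists for $a\gg0$.

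Twisting and inverting $[m]^\sharp$ gives $\sigma_{B+i\varepsilon L}$ for every rational $B$ and arbitrarily small $\varepsilon$. The operation $\sigma\mapsto\sigma[\eta]$ then gives $\sigma_{B+i\omega}$ for every rational $B$ and every ample $\omega$.

Let $\|\cdot\|_\omega$ be the operator norm on $(1,1)$-classes defined by the Hermitian form $\omega$. Let $E$ be $\sigma_\Omega$-semistable. By (4), the polynomial $\eta\mapsto Z_{\Omega-i\eta}(E)/Z_\Omega(E)$ is bounded by $1$ on the real ball $\|\eta-\omega/2\|_\omega\le\frac12$. Its degree is at most $g$, and it has at most $g^2$ variables. Equivalence of norms, made uniform by John's ellipsoid theorem, gives
$$|Z_{\Omega+D}(E)-Z_\Omega(E)|\le C\|D\|_\omega|Z_\Omega(E)|\qquad(D\in\mathrm{NS}(X)_{\mathbb C},\ \|D\|_\omega\le1),\tag{5}$$
where **$C$ depends only on $g$**.

By (5) and (T1), $\sigma_\Omega$ exists for all real $B$, and the proof of (5) then applies to all $\Omega$. Continuity follows from (T1) and uniqueness. This proves Theorem A. ∎

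Lemma 2.1 and (5) also give, after enlarging $C$,
$$d(\sigma_\Omega,\sigma_{\Omega+D})\le C\|D\|_\omega\qquad(\|D\|_\omega\le\tfrac12).\tag{6}$$

Let $\mathcal E$ be a semihomogeneous bundle with $c_1/\mathrm{rk}=\Delta$. For suitable $m$, the bundle $[m]^*\mathcal E$ is filtered by line bundles of class $m^2\Delta$ [Mu]. So (3) gives
$$\mathcal E\otimes\mathcal P_\Omega(\phi)\subset\mathcal P_{\Omega+\Delta}(\phi).\tag{7}$$

## 5. Proof of Theorem B

Let $p:X\times Y\to Y$ be the projection from a product of abelian varieties, with $\dim X=g$. Represent $\Theta\in\mathrm{NS}(X\times Y)_{\mathbb C}$ by a block matrix $M=(M_{jk})$, so that real classes are Hermitian. Suppose its restriction $\Theta_X$ to a fibre lies in $T(X)$. Completing the square in the exterior algebra gives
$$p_*e^{-\Theta}=\Big(\int_Xe^{-\Theta_X}\Big)\,e^{-\Theta'},$$
where $\Theta'\in \mathrm{NS}(Y)_{\mathbb C}$ has matrix $M'=M_{22}-M_{21}M_{11}^{-1}M_{12}$. Moreover
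$$v^*M'v=w^*Mw\qquad\text{for }w=(-M_{11}^{-1}M_{12}v,\,v).\tag{8}$$
In particular, $\Theta\in T(X\times Y)$ implies $\Theta'\in T(Y)$.

**Proposition 5.1.** *For $\Theta\in T(X\times Y)$ and $\theta=\theta(\Theta_X)$,*
$$p^*\mathcal P_{\Theta'}(\phi)\subset\mathcal P_\Theta(\phi+\theta-g),\qquad p_*\mathcal P_\Theta(\phi)\subset\mathcal P_{\Theta'}([\phi-\theta,\ \phi-\theta+g]).$$

*Proof.* The Mukai transform in the first factor identifies $p^*$ with pushforward along $\{0\}\times Y\subset\widehat X\times Y$. Transport $\sigma_\Theta$ by this equivalence. Lemma 3.1, for the projection to $\widehat X$ and $K=\mathcal O_0$, verifies the hypothesis of (T2). So the categories $\{E:p^*E\in\mathcal P_\Theta(\phi)\}$ define a stability condition $\tau$ on $Y$, with charge $(\int_X e^{-\Theta_X})Z_{\Theta'}$.

It has full support because $p^*$ is injective on numerical classes. It is tame because (3) and (6) give
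$$\delta(\tau^{(m)},L)\le d(\sigma_\Theta,\sigma_{\Theta+p^*L/m^2})\to0.$$

The phase of $p^*\mathcal O_y$ is continuous in $\Theta$. It therefore equals $1+\theta-g+2n$ for a fixed integer $n$. There are nonzero maps $p^*\mathcal O_y\to\mathcal O_{(x,y)}$ and $\mathcal O_{(x,y)}\to p^*\mathcal O_y[g]$, so this phase lies in $[1-g,1]$. Since $\theta$ takes every value in $(0,g)$, we get $n=0$.

Proposition 3.3 now gives the first inclusion. The second follows from the adjunctions $p^*\dashv p_*\dashv p^*[g]$. ∎

*Proof of Theorem B.* By Orlov [Or, §§2–3], the kernel $\mathcal E$ is a sheaf up to shift, and $\Phi$ intertwines the actions of $X\times\widehat X$ and $Y\times\widehat Y$. By generic flatness, the objects $\Phi(\mathcal O_x)$ are thus, up to shift, translates and $\mathrm{Pic}^0$-twists of one sheaf. A sufficiently ample twist followed by the Mukai transform turns them into vector bundles. So it suffices to treat kernels that are vector bundles.

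In that case the group of translations and twists preserving $\mathcal E$ has dimension $2g$, so $\mathcal E$ is semihomogeneous [Mu, §5]. Put $\Delta=c_1(\mathcal E)/\mathrm{rk}\,\mathcal E$.

Let $\Omega'$ be the Schur complement of $p_X^*\Omega+\Delta$. Then $\Phi^H(e^\Omega)\in\mathbb C^*e^{\Omega'}$. The mixed block of $\Delta$ is invertible, since otherwise $\Phi^H$ would not map onto $H^*(Y)$. So $\Omega'\in T(Y)$ by (8).

Fix an ample $H_Y$ and $b\in\mathbb H$, and put $\beta=\frac g\pi\arg b$ and $\vartheta=\theta(\Omega+D_X)$. Let $E\in\mathcal P_\Omega(\phi)$. By Proposition 5.1 for $p_X$ and by (7), the object $\mathcal E\otimes p_X^*E$ is semistable of phase $\phi+\beta-g$ for the class
$$\Theta=p_X^*\Omega+b\,p_Y^*H_Y+\Delta.$$
Proposition 5.1 for $p_Y$ gives
$$\Phi(E)\in\mathcal P_{\Omega'+bH_Y}\big([\phi-\vartheta+\beta-g,\ \phi-\vartheta+\beta]\big).$$
Letting $b\to0$ with $\beta\to0$ gives $\phi^+_{\Omega'}(\Phi E)\le\phi-\vartheta$. Letting $b\to0$ with $\beta\to g$ gives $\phi^-_{\Omega'}(\Phi E)\ge\phi-\vartheta$. An inclusion of slicings is an equality, so the theorem follows. ∎

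## 6. Proof of Theorem C

The idea is to compare $X$ with an abelian variety $Y$ whose polarization splits over $\mathbb R$ into $g$ forms of rank one. On $Y$, Theorem A allows $g$ independent parameters $z_j$. If $Y$ is close to a very general abelian variety, the resulting charge agrees with $\langle\,\cdot\,,f\rangle$ on all objects of bounded mass. A common finite cover of $X$ and $Y$ then transfers the estimate (5) to $X$.

Using isogenies, twists, the $\mathbb C$-action and a rescaling of $x$, we may assume that $B=0$, that $H=L_X$ is very ample, that $f=-\prod(x-z_j)$ and that $\psi=1$. Put
$$z_j(t)=(1-t)i+tz_j,\qquad f_t=-\prod(x-z_j(t)).$$
By Lemma 2.1, the existence of a tame $\sigma_{f,1}$ follows from the next statement.

**Proposition 6.1.** *There is a constant $K$, depending only on $g$ and the $z_j$, with the following property. If $\sigma_t$, $t\in[0,T]$, lifts $\langle\,\cdot\,,f_t\rangle$ starting from $\sigma_{iH}$, then every $\sigma_T$-semistable $E$ satisfies $|\langle E,\dot f_T\rangle|\le4K|\langle E,f_T\rangle|$.*

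*Proof.* Fix the lift and $E$. Let $a=m^2$ be large. On an abelian variety with a chosen line bundle $L$, write $\langle\ ,\ \rangle_a$ for the pairing defined by $aL$. It depends only on the Hilbert polynomial of the object. Put $\sigma^X_t=\sigma_t^{(m)}$, which has charge $\langle\,\cdot\,,f_t\rangle_a$.

**Step 1: the varieties $Y_n$.** By Mattuck's theorem [BL, §17.4], there is a principally polarized $Y_\infty$ of dimension $g$ whose Hodge classes are polynomials in the polarization. Choose principally polarized $Y_n$ whose period matrices have entries in $\mathbb Q(i)$ and converge to that of $Y_\infty$.

Let $Y$ be any of the $Y_n$, and let $L_Y$ be three times its polarization. Since $Y$ is isogenous to $(\mathbb C/\mathbb Z[i])^g$, we have $\mathrm{NS}(Y)_{\mathbb C}=H^{1,1}(Y)$. Write $L_Y=H_1+\dots+H_g$ with $H_j$ semipositive real classes of rank one. Put
$$\Omega_t=a\sum z_j(t)H_j,\qquad\sigma^Y_t=\sigma_{\Omega_t}.$$
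Evaluating on the classes $e^{uL_Y}$ shows that
$$Z_{\Omega_t}(F)=\langle F,f_t\rangle_a\qquad\text{if }\mathrm{ch}F\in\mathbb Q[L_Y].\tag{9}$$
By (5), $|\dot Z_{\Omega_t}|\le K|Z_{\Omega_t}|$ on $\sigma_t^Y$-semistable objects, where $K$ depends only on $g$ and the $z_j$.

We also have the following.

> $(*)$ For fixed $a$ and $R$, and for $n\gg0$, every $F\in D^b(Y_n)$ of $\sigma_0^Y$-mass at most $R$ has $\mathrm{ch}F\in\mathbb Q[L_Y]$.

Indeed, (5) bounds $\int e^{-iaL_Y-D}\mathrm{ch}F$ for all $D$ in the unit ball of $H^{1,1}$. These exponentials span $\bigoplus H^{p,p}$. So the Hodge norm of $\mathrm{ch}F$ is bounded independently of $n$.

Identify all the lattices $H^*(Y_n,\mathbb Z)$ with $H^*(Y_\infty,\mathbb Z)$. The Hodge norms converge, so $g!\,\mathrm{ch}F$ lies in a fixed finite set. An element of this set outside $\mathbb Q[L_Y]$ is not a Hodge class on $Y_\infty$. It is therefore not a Hodge class on $Y_n$ for $n\gg0$. This proves $(*)$.

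**Step 2: a common cover.** Choose finite maps $\pi_X:X\to\mathbb P^g$ and $\pi_Y:Y\to\mathbb P^g$ that pull $\mathcal O(1)$ back to $L_X$ and $L_Y$. After moving $\pi_Y$ by a general automorphism of $\mathbb P^g$, the fibre product
$$\Gamma=X\times_{\mathbb P^g}Y$$
is smooth by Kleiman's transversality theorem. The projections $q_X,q_Y$ are finite and flat, and $q_X^*L_X\cong q_Y^*L_Y$.

Let $q$ be either projection, let $L$ and $\sigma_t^\bullet=(Z_t^\bullet,\mathcal P_t)$ be the data on its target, and put $V=q_*\mathcal O_\Gamma$. Take $m$ so large that
$$(g+1)\,\delta(\sigma^\bullet_t,L)\le\varepsilon:=\tfrac1{10}\qquad\text{for all }t\in[0,T].$$
On $X$ this is possible by Lemma 3.2, compactness and the Lipschitz property of $\delta$. On $Y$ it is possible uniformly in $n$, by (6).

The bundle $V$ is the pullback of $V_0=\pi_*\mathcal O$, where $\pi$ is the map to $\mathbb P^g$ from the other abelian variety. Ample line bundles on that variety have no higher cohomology, so $V_0$ is $(g+1)$-regular. Duality gives $V_0^\vee=V_0(g+1)$. Thus $V^\vee$ has a finite left resolution whose $j$-th term is a sum of copies of $L^{-j}$.

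For $F\in\mathcal P_t(\phi)$, this gives $\phi^-(F\otimes V^\vee)\ge\phi$ and $\phi^-(F\otimes V)\ge\phi-\varepsilon$. Adjunction gives the upper bounds in
$$F\otimes V,\ F\otimes V^\vee\in\mathcal P_t([\phi-\varepsilon,\phi+\varepsilon]).\tag{10}$$

**Step 3: a stability condition on $\Gamma$.** For a stability condition $\tau$ on $\Gamma$ and $\sigma$ on the target of $q$, define the *amplitude* of $q_*$ as
$$\sup\{|\phi_\sigma^\pm(q_*G)-\phi_\tau(G)|:G\text{ is }\tau\text{-semistable}\}.$$
We construct $\tau_0$ with charge $Z_0^X\circ q_{X*}=Z_0^Y\circ q_{Y*}$, for which both amplitudes are less than $\frac14$.

By (6), there is $a_0=a_0(g)$ such that $\sigma_{w_1L_X+w_2L_Y}$ on $X\times Y$ has $\delta\le\frac12$ for both $L_X$ and $L_Y$ whenever $\operatorname{Im}w_1,\operatorname{Im}w_2\ge a_0$.

Pull back Beilinson's resolution of the diagonal of $\mathbb P^g$, and resolve each $\Omega^j_{\mathbb P^g}(j)$ by the Koszul complex. This exhibits $\mathcal O_\Gamma$ as an iterated extension of $\mathcal O$ and of objects
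$$L_X^{-j}\boxtimes L_Y^{-k}[j+k-1],\qquad j,k\ge1.$$
Since $j+k-1\ge(j+k)/2$, (T2) applies to the inclusion $\iota:\Gamma\to X\times Y$.

Put $\tau_0=\iota^\sharp\sigma_{w_1L_X+w_2L_Y}$ with $w_1+w_2=ia$. Its charge is the required one for every such $(w_1,w_2)$. By continuity and (T1), $\tau_0$ is independent of the choice. On $\Gamma$ we use the lattice of numerical classes of the objects $\iota_*G$.

For $G$ semistable of phase $\phi$, Proposition 5.1 gives
$$q_{X*}G\in\mathcal P_{w_1L_X}\Big(\big[\phi-\tfrac g\pi\arg w_2,\ \phi+g-\tfrac g\pi\arg w_2\big]\Big).$$
Use $w_2=b+ia_0$ for the lower bound and $w_2=-b+ia_0$ for the upper bound, with $b=b(g)$ large. For $a\gg b$, (6) makes $d(\sigma_{w_1L_X},\sigma_{iaL_X})$ small. So the amplitude of $q_{X*}$ is less than $\frac14$, and the same holds for $q_{Y*}$. The required size of $a$ is independent of $n$.

**Step 4: lifting both paths to $\Gamma$.** Suppose $\tau$ has charge $Z_t^\bullet\circ q_*$ and amplitude less than $\frac14$ relative to $\sigma_t^\bullet$. We claim that the amplitude is at most $\varepsilon$.

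Let $A\to G\to A'$ be the triangle in which $A$ is the top HN factor of $G$, of phase $\phi$. The charge of $q_*A$ has argument $\pi\phi$, so $\phi^+(q_*A)\ge\phi$. Also $\phi^+(q_*A'[-1])<\phi$. This and the dual argument give
$$\phi^-(q_*G)\le\phi^-(G)\le\phi^+(G)\le\phi^+(q_*G).\tag{11}$$
Now $q_*q^*F=F\otimes V$ and $q_*q^!F=F\otimes V^\vee$. By (10) and (11), $q^*$ and $q^!$ move phases by at most $\varepsilon$. By adjunction, so does $q_*$. This proves the claim.

The amplitude is continuous along any lift of $Z^\bullet_t\circ q_*$ starting at $\tau_0$, so it stays at most $\varepsilon$. Hence $\mathsf m(q_*G)\le2|Z_t^\bullet(q_*G)|$ for semistable $G$. A bound for $|\dot Z/Z|$ on the target therefore gives twice that bound on $\Gamma$.

Lemma 2.1 now gives two paths $\tau^X_t$ and $\tau^Y_t$, $t\in[0,T]$, both starting at $\tau_0$. Along $\tau^Y_t$ we have $|\dot Z/Z|\le2K$ on semistable objects. Along both paths we have $|\dot Z/Z|\le K'$, where $K'\ge1$ may depend on the lift $\sigma_t$ but not on $n$.

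**Step 5: the two paths agree on objects of bounded mass.** Write $\mathsf m_0$ for the $\tau_0$-mass. Fix $R_0$, and put
$$M=e^{2K'},\qquad N=\lceil K'\rceil,\qquad R=M^NR_0.$$
By Lemma 2.1, a truncation of $G$ at any point of either path has $\mathsf m_0\le M\,\mathsf m_0(G)$.

If $\mathsf m_0(G)\le R$, then $q_{Y*}G$ has $\sigma^Y_0$-mass at most $2R$. It also has the same Hilbert polynomial as $q_{X*}G$. So for $n\gg0$, $(*)$ and (9) give
$$Z_t^Y(q_{Y*}G)=\langle q_{X*}G,f_t\rangle_a\qquad\text{for all }t\in[0,1].\tag{12}$$

Suppose $\tau^X_t$ and $\tau^Y_t$ have the same $\phi^\pm$ on objects with $\mathsf m_0\le R'$, where $R'\le R$. At $t'=t+T/N$, their $\phi^\pm$ on these objects differ by at most $2/\pi<1$. By (12) and Lemma 2.2, they agree at $t'$ on objects with $\mathsf m_0\le R'/M$.

After $N$ steps, $\tau_T^X$ and $\tau_T^Y$ have the same $\phi^\pm$ on all objects with $\mathsf m_0\le R_0$.

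**Step 6: conclusion.** Put $G=q_X^*[m]^*E$, so that $q_{X*}G=[m]^*E\otimes V$. The class $\mathrm{ch}V=\sum\gamma_jL_X^j$ is determined by the Hilbert polynomial of $(Y,L_Y)$. It is therefore independent of $m$ and $n$.

By (10) and (11), the $\tau^X_T$-phases of $G$ lie in an interval of length $2\varepsilon$. So $\mathsf m_0(G)$ is bounded by some $R_0$ independent of $n$. By Step 5, for $n\gg0$ the $\tau_T^Y$-phases of $G$ lie in the same interval.

The bound $2K$ on $\tau^Y_T$, together with (12), now gives
$$|\langle[m]^*E\otimes V,\dot f_T\rangle_a|\le2K\,\mathsf m_{\tau^Y_T}(G)\le4K\,|\langle[m]^*E\otimes V,f_T\rangle_a|.$$
For any polynomial $h$, we have $m^{-2g}\langle[m]^*E\otimes V,h\rangle_a\to\gamma_0\langle E,h\rangle$ as $m\to\infty$, with $\gamma_0>0$. The proposition follows. ∎

*End of the proof of Theorem C.* By (T1) and Proposition 3.3, the map $(f,\psi)\mapsto\sigma_{f,\psi}$ is an open embedding into $\mathrm{Stab}_\Lambda(X)$.

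For $c\in\mathbb Q$, let $S_c$ be a simple semihomogeneous bundle with $c_1/\mathrm{rk}=B+cH$. Then $\langle S_c,h\rangle$ is a fixed positive multiple of $h(c)$. In any limit of the $\sigma_{f,\psi}$, all the $S_c$ remain semistable. The support property then gives $|f(c)|\ge\kappa(1+|c|)^g$ for the limit polynomial $f$ and some $\kappa>0$.

So $f$ has degree $g$ and no real root, and hence lies in $\mathcal U$. The image is therefore closed. ∎

## 7. Proof of Theorem D

### The aisles

Let $u\in C_g$. By the Hermite–Biehler theorem, for real $q$ of degree at most $g$, the polynomial $f=q+ip_u$ lies in $\mathcal U$ exactly when $q(u_j)p_u'(u_j)>0$ for all $j$. This condition is convex in $q$. For such $f$, take $\psi\in(0,1)$ and put
$$U(u)=\mathcal P_{f,\psi}(>0).$$

This does not depend on $q$. Indeed, take two nearby choices $\mathcal P,\mathcal Q$ and $E\in\mathcal P(\le0)$. Its truncation $A\in\mathcal Q(>0)$ lies in $\mathcal Q((0,\frac12))\cap\mathcal P((-\frac12,0])$. The sign of $\langle A,p_u\rangle$ forces $A=0$.

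Suppose $u_1<u_1'<u_2<\dots<u_g<u_g'$. For $f=-p_{u'}+ip_u$ we have $U(u')=\mathcal P_{f,3/4}(>\frac12)$. Hence
$$U(u)[1]\subset U(u')\subset U(u).\tag{13}$$
Chaining small moves gives $U(u')\subset U(u)$ whenever $u'>u$ in every coordinate. By continuity of $\phi^-$, we get $U(u)=\bigcup_{u'>u}U(u')$.

Regard $t\in C_k$ as the $g$-tuple $(-\infty,\dots,-\infty,t_1,\dots,t_k)$, and define
$$U(t)=\bigcup_{u\in C_g,\ u>t}U(u),\qquad\mathcal A_t=U(t)\cap(U(t)[1])^\perp.$$
The union is directed. It has two properties.

* **(M1)** $U(t)$ decreases as $t$ increases. If $t^n\ge t$ and $t^n\to t$, then $U(t)=\bigcup U(t^n)$.
* **(M2)** If $r,r'\in C_k$ and $r'_j<r_{j+1}$ for all $j<k$, then $U(r)[1]\subset U(r')$.

(M1) follows from the definition. For (M2), given $u>r$, apply (13) with $u'_j$ just below $u_{j+1}$ and $u'_g$ large.

### Descending induction

We prove the following statements for all $r\in C_k$, by descending induction on $k$.

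* **(a)** $U(r)$ is the aisle of a bounded t-structure.
* **(b)** $\langle\,\cdot\,,p_r\rangle\ge0$ on $\mathcal A_r$.
* **(c)** If $E\in\mathcal A_r$ and $\langle E,p_r\rangle=0$, then $E\in U(r')$ for all $r'$ as in (M2).

For $k=g$, (a) and (b) are clear. In (c), $E$ has phase $1$. So it lies in $U(u')$ for every $u'$ interlacing $r$ as in (13), and we can take $u'>r'$.

Assume (a)–(c) for some $k\ge1$. Let $t\prec s$ with $s\in C_k$, and put $t_0=-\infty$ and $t_k=+\infty$. For $\mu\in\mathbb R$, let $s(\mu)\in C_k$ be the roots of $p_s-\mu p_t$. The root $s(\mu)_j$ increases from $t_{j-1}$ to $t_j$ as $\mu$ runs through $\mathbb R$. Put $U_\mu=U(s(\mu))$. By (M1) and (M2),
$$U(t)=\bigcup_\mu U_\mu,\qquad U(t)[1]\subset U_\mu\subset U(t).\tag{14}$$

Fix $E\in D^b(X)$, and let $E_\mu\to E$ be its truncation in $U_\mu$. We write cones as quotients. For $\mu<\mu'$, the *slice* $F=E_\mu/E_{\mu'}$ lies in $U_\mu\cap U_{\mu'}^\perp$. Hence $F\in\mathcal A_{s(\mu)}$ and $F[1]\in\mathcal A_{s(\mu')}$. If $F\ne0$, then (b) and (c) give
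$$\langle F,p_s-\mu p_t\rangle>0\ge\langle F,p_s-\mu'p_t\rangle.$$
Equivalently,
$$\langle F,p_t\rangle>0,\qquad\nu(F):=\frac{\langle F,p_s\rangle}{\langle F,p_t\rangle}\in(\mu,\mu'].\tag{15}$$

**The function $\mu\mapsto E_\mu$ has finitely many jumps.** First consider $0\le\mu<\mu'$. For every $r$ in the box $t_{j-1}<r_j<s_j$, we have $U_0\subset U(r)$ and $U(r)[1]\subset U_{\mu'}$. So $F\in\mathcal A_r$ and $\langle F,p_r\rangle\ge0$.

These $p_r$ form an open set of monic polynomials of degree $k$. By (15), the inequality is therefore strict if $F\ne0$. Fix a rational $r$ in the box, so that $\langle\,\cdot\,,p_r\rangle$ has discrete image. Every $E_0/E_{\mu'}$ is a quotient in $\mathcal A_r$ of the fixed object $H^0_{\mathcal A_r}(E_0)$. This bounds the number of nonzero slices in any partition of $[0,\infty)$.

For $\mu<\mu'\le0$, use the box $s_j<r_j<t_j$. Now $F[1]\in\mathcal A_r$, and $(E_\mu/E_0)[1]$ is a subobject of the fixed object $H^1_{\mathcal A_r}(E/E_0)$. The same count applies.

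**Proof of (a) for $t$.** The object $E_\mu$ is constant for $\mu\ll0$. It lies in $U(t)$, and its cone lies in $\bigcap U_\mu^\perp=U(t)^\perp$. So $U(t)$ is an aisle, and it is bounded by (14).

**Proof of (b), (c) and part 2.** Let $E\in\mathcal A_t$. By (14), the $E_\mu$ form a finite filtration of $E$ in $\mathcal A_t$. It is right-continuous in $\mu$ by (M1). By (15), the factor at a jump $\mu_0$ has $\langle\,\cdot\,,p_t\rangle>0$ and slope $\nu=\mu_0$.

The first term $E_\infty$, which is $E_\mu$ for $\mu\gg0$, lies in every $\mathcal A_{s(\mu)}$. So $\langle E_\infty,p_s-\mu p_t\rangle\ge0$ for all $\mu$, which means
$$\langle E_\infty,p_t\rangle=0,\qquad\langle E_\infty,p_s\rangle\ge0.$$
This proves (b), and shows that $\langle E,-p_s+ip_t\rangle\in\mathbb H\cup\mathbb R_{\le0}$.

If $\langle E,p_t\rangle=0$, then $E=E_\infty\in U(s)$ for every $s\succ t$. Given $t'$ with $t'_j<t_{j+1}$, choose $s$ with $s_{j+1}>t'_j$ for all $j$. Then $U(s)\subset U(t')$, which proves (c).

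The factor at $\mu_0$ lies in $U_{\mu_0}^\perp$, and so do its subobjects in $\mathcal A_t$. By their own filtrations, its nonzero subobjects have slope at most $\mu_0$. The factor is therefore semistable, and our filtration is the HN filtration. The tilt at slope $0$ has aisle $U_0=U(s)$. This completes the induction and proves part 2.

### The remaining parts

**Part 3.** Up to a positive scalar, $f=-p_s+i\kappa p_t$ with $\kappa>0$ and $t\prec s$. Rotating the charge gives $\mathcal P_{f,1}(>\epsilon)=U_{-\kappa\cot\pi\epsilon}$ for $0<\epsilon<1$. Let $\epsilon\to0$ and use (14).

**Part 4.** For any $\rho_j>0$, the polynomial $xp_t-\sum\rho_j\,p_t/(x-t_j)$ equals $p_s$ for some $s\succ t$. By part 2, $\langle E[1],p_s\rangle\ge0$. Now let all $\rho_j\to0$, or let one $\rho_j\to\infty$.

**Part 1.** Let $f\in\mathcal U$ have roots $z_j$. The phase of $S_c$ in $\sigma_{f,\psi}$ is
$$\psi+\frac1\pi\sum_j\arg(c-z_j),\qquad\arg\in(-\pi,0).$$
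Indeed, by continuity this holds up to a fixed even integer. That integer is zero, because the nonzero maps $S_c\to\mathcal O_x$ and $\mathcal O_x\to S_c[g]$ confine the phase to $[\psi-g,\psi]$.

The displayed function increases in $c$, and it is an integer exactly at the roots of $\operatorname{Im}f$. This gives the following statement, first for $t\in C_g$ and then for all $t$ by taking $u>t$ close to $t$:
$$S_c[n]\in\mathcal A_t,\qquad n=\#\{j:t_j\ge c\}.\tag{16}$$
Taking $c=t_j$ shows that the first inequality of part 4 is sharp.

Every $\mathcal O_x$ lies in every $\mathcal A_u$ with $u\in C_g$, and hence in $\mathcal A_\emptyset$. This forces $U(\emptyset)\subset D^{\le0}$. By (16), $S_0\otimes L^{-n}\in U(\emptyset)$ for all $n$, where $L$ is ample and proportional to $H$. Serre's theorems then give $U(\emptyset)^\perp\subset D^{\ge1}$. Hence $U(\emptyset)=D^{\le0}$. ∎

## 8. Proof of Corollary E

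**Iterated tilts.** Let $t\in C_{g-1}$ be the roots of $\operatorname{Im}(x-z)^g$. By Rolle's theorem, the roots of the successive derivatives of $p_t$ form a chain
$$\emptyset\prec t^{(1)}\prec\dots\prec t^{(g-1)}=t.$$
By Theorem D, tilting along this chain, or along any other chain ending at $t$, gives the heart of $\sigma_{B+zH}$.

**Conjecture 4.2.** In the notation of [P1], take $u=\lambda e^{ik\pi/g}$ and $\Omega_k=-D_X+u\ell_X$. By [P1, Theorem 3.1], the class $\Omega'$ of Theorem B is $\Omega_k'=D_Y-\ell_Y/u$. Also $\vartheta=\theta(u\ell_X)=k$. So
$$\Phi_{\mathcal E}[k]\big(\mathcal P_{\Omega_k}((0,1])\big)=\mathcal P_{\Omega'_k}((0,1])$$
for all $g$, all $\lambda>0$ and all $1\le k\le g-1$.

**The truncated charges.** Conjecture 2.3 of [P1] uses the charges
$$Z^{(k)}=-i^{g-k}\int e^{-i\omega}\,\mathrm{ch}^B_{\le k}.$$
We apply the truncation after twisting by $B$, as is needed for $Z^{(1)}$ to give slope stability. The counterexample below has $B=0$, where the order does not matter.

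Put $a_j=\binom gj$ and
$$T_k(y)=\sum_{j\le k}a_jy^j,\qquad P_k=a_kx^k-a_{k-2}x^{k-2}+\cdots.$$
For the class $B+(\beta+i\alpha)H$, the charge $Z^{(k)}$ is $\alpha^g$ times the pairing with
$$-i^{-k}T_k(ix)=-P_k+iP_{k-1},$$
after replacing $x$ by $(x-\beta)/\alpha$.

Call $T_k$ *stable* if all its roots have negative real part. In that case the roots of $P_{k-1}$ and $P_k$ are real and interlace. So if $T_1,\dots,T_g$ are all stable, Theorem D shows that Piyaratne's construction yields $\sigma_{B+(\beta+i\alpha)H}$.

The polynomials $T_1$, $T_2$, $T_{g-1}=(1+y)^g-y^g$ and $T_g$ are stable. By the Routh–Hurwitz criterion, $T_3$ and $T_4$ are stable, because
$$a_1a_2-a_3=\tfrac13g(g^2-1)>0,\qquad a_3(a_1a_2-a_3)>a_1^2a_4.$$
By the same criterion, $T_5$ is stable exactly when the number
$$\mathcal R=(a_1a_4-a_5)^2-(a_1a_2-a_3)(a_3a_4-a_2a_5)=\frac{(g+1)^2g(g-1)\,a_4}{225}\,(g^2-25g+36)$$
is negative. This holds for $5\le g\le23$. Hence all $T_k$ are stable for $g\le7$.

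Now let $g\ge24$, so that $\mathcal R>0$. Take $B=0$ and $\omega=\alpha H$. The first four tilts give the heart $\mathcal A_t$, where $t/\alpha$ consists of the roots of $P_4$.

The number $\mathcal R$ is the resultant of $P_4$ and $P_5/x$, viewed as quadratics in $x^2$. So $P_5$ has the same sign at the two positive roots of $P_4$. Any $p_s$ with $s\succ t$ has opposite signs at the corresponding entries of $t$. Thus $P_5(\xi)\,p_s(\alpha\xi)<0$ for one positive root $\xi$ of $P_4$, and this root does not depend on $\alpha$ or $s$.

Take $\alpha=1/\xi$. By (16), a shift $E$ of $S_1$ lies in $\mathcal A_t$. It has $\langle E,p_t\rangle=0$, and so $\langle E,p_s\rangle>0$ by Theorem D. Therefore $Z^{(5)}(E)\in\mathbb R_{>0}$, and $(Z^{(5)},\mathcal A_t)$ is not a very weak stability condition. ∎

For $8\le g\le23$, I have not determined whether these particular intermediate charges work. The chain of derivatives works in every dimension.
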